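\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\K}{\mathscr K}
\newcommand{\Bas}{\mathscr B}
\newcommand{\m}{\mathfrak m}
\newcommand{\step}[1]{\par\medskip\noindent{\em #1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Leb}{Leb}

\title[Physical measures for almost every diffeomorphism]{Physical measures for almost every diffeomorphism with positive Lyapunov exponents}
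\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be a closed manifold of any dimension. We show that for almost every $C^\infty$ diffeomorphism of $M$, in the sense of prevalence, Lebesgue almost every point with a positive upper Lyapunov exponent lies in the basin of an ergodic SRB measure. No domination is assumed, and zero exponents are allowed. For the same diffeomorphisms: (1) every SRB measure is physical, and only finitely many have an exponent larger than a given $\chi>0$ (the part of a conjecture of J.~Palis which concerns chaotic orbits), and (2) the dimension of every SRB measure equals its Lyapunov dimension (a conjecture of J.~Kaplan and J.~Yorke).
\end{abstract}
\maketitle
\tableofcontents

\addtocounter{part}{-1}
\part{Introduction and statement of results}
\addtocounter{section}{1}

\subsection{Results}
Let $f$ be a $C^\infty$ diffeomorphism of a closed manifold $M$ of dimension $d$. The {\em basin} $\Bas(\mu)$ of an invariant probability measure $\mu$ is the set of points $x$ such that $\frac1n\sum_{t<n}\delta_{f^tx}\to\mu$. The measure is {\em physical} if its basin has positive volume. We write $\la_1\geq\dots\geq\la_d$ for the Lyapunov exponents of an ergodic measure. An {\em SRB measure} is an ergodic measure with $\la_1>0$ whose conditional measures on unstable manifolds are absolutely continuous. It may have zero exponents.

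On a surface, positive entropy forces hyperbolicity. This fact underlies Sarig's Markov partitions \cite{Sa} and the later work which describes the chaotic orbits of surface diffeomorphisms by countably many measures \cite{BCS1,Bu}. In higher dimension there is no such description for all $f$. If $A$ is a hyperbolic automorphism of $\mathbb T^2$, then $A\times\mathrm{id}$ on $\mathbb T^3$ has uncountably many SRB measures, and none is physical. The product of $A$ with the time one map of Bowen's heteroclinic ``eye'' has an open set of points with a positive exponent and no limit statistics.

Palis conjectured that such examples are exceptional, and that typical orbits of typical systems are described by physical measures \cite{Pa}. We prove this for orbits with a positive exponent. The meaning of ``almost every $f$'' is given in \S\ref{S_ae}.

\begin{thm}\label{T_basin}
For almost every $f$, Lebesgue almost every point $x$ such that $\limsup_{n\to\infty}\frac1n\log\|Df^n(x)\|>0$ belongs to the basin of an SRB measure.
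\end{thm}

\begin{thm}\label{T_finite}
For almost every $f$, every SRB measure is physical, so there are at most countably many of them. For each $\chi>0$, only finitely many satisfy $\la_1>\chi$.
\end{thm}

These theorems settle the existence and finiteness of physical measures for typical partially hyperbolic systems, whatever the dimension or the behavior of the center:

\begin{cor}\label{C_PH}
Almost every diffeomorphism which has a dominated splitting $TM=E^u\oplus E^{cs}$, with $E^u\neq0$ uniformly expanded, has finitely many physical measures. They are SRB measures, and their basins cover a set of full volume.
\end{cor}

Put $\Lambda_j:=\la_1+\dots+\la_j$, and let $j$ be the largest index with $\Lambda_j\geq0$. The {\em Lyapunov dimension} $\dim_L\mu$ is $j+\Lambda_j/|\la_{j+1}|$ if $j<d$, and $d$ if $j=d$. Kaplan and Yorke conjectured that it is typically the dimension of the natural measure of an attractor \cite{KY,FKYY}.

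\begin{thm}\label{T_KY}
For almost every $f$, every SRB measure $\mu$ satisfies
\begin{equation}\label{e_KY}
\lim_{\rho\to0}\frac{\log\mu(B(x,\rho))}{\log\rho}=\dim_L\mu\qquad\text{for $\mu$--a.e. }x.
\end{equation}
\end{thm}

The proofs also give a rigidity statement.

\begin{thm}\label{T_Gibbs}
For almost every $f$, an ergodic measure whose conditional measures on a strong unstable lamination of positive dimension are absolutely continuous is an SRB measure.
\end{thm}

We say nothing about orbits without positive exponents, about Baire generic diffeomorphisms, or about typical volume preserving ones.

\subsection{Almost every diffeomorphism}\label{S_ae}
Embed $M$ in $\R^D$, and let $\Pi$ be the nearest point projection from a tubular neighborhood onto $M$. Fix a smooth $\varphi:\R^D\to[0,1]$ which equals one on $[-1,1]^D$ and is supported in $[-2,2]^D$.

A {\em site of level} $k\geq1$ is a pair $Q=(k,z)$, with $z\in2^{-k}\Z^D$, such that the cube $S_Q:=z+2^{-k}[-2,2]^D$ meets $M$. Let $\omega_Q=(u_Q,B_Q)$ be independent and uniformly distributed in $[-1,1]^D\times[-1,1]^{D\times D}$, and put
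$$
X_\omega(x):=\sum_{Q=(k,z)}k^{-k}\,\varphi\bigl(2^k(x-z)\bigr)\bigl(u_Q+2^kB_Q(x-z)\bigr).
$$
The law of $X_\omega$ is a compactly supported measure on $C^\infty(M,\R^D)$.

Let $\mathscr U\subset C^\infty(M,\R^D)$ be the open set of maps $F$ for which $\Pi\circ F$ is defined and is a diffeomorphism. A property holds for {\em almost every diffeomorphism} if for {\em every} $F_0\in C^\infty(M,\R^D)$, the event that $F=F_0+X_\omega$ lies in $\mathscr U$ and $\Pi\circ F$ lacks the property has probability zero. This is prevalence in the sense of \cite{HSY}. The proofs apply without change to $tX_\omega$, $t>0$.

If $F\in\mathscr U$, then $F$ stays in $\mathscr U$ under all changes of the variables of sufficiently high level. We condition on the other variables and absorb them in $F_0$. So {\em we assume from now on that only sites above some level occur, and that $f=\Pi\circ F$ is a diffeomorphism for every $\omega$}. These diffeomorphisms form a $C^\infty$ compact set.

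\subsection{Comparison to other results in the literature}\

{\em Surfaces.} Sarig proved that a $C^{1+\beta}$ surface diffeomorphism with positive entropy has at most countably many ergodic measures of maximal entropy \cite{Sa}. Buzzi, Crovisier and Sarig proved finiteness in the $C^\infty$ case \cite{BCS1}. Burguet proved the conclusion of Theorem \ref{T_basin} for {\em every} $C^\infty$ surface diffeomorphism \cite{Bu}; see also \cite{BCS2}. On surfaces, (\ref{e_KY}) follows from Young's formula \cite{Y}.

{\em Higher dimension.} The coding of \cite{BO}, and the finiteness theorems for measures of maximal entropy in \cite{BCS3,BLT}, concern hyperbolic measures. The work closest to Theorem \ref{T_basin} is by Ben Ovadia and Burguet \cite{BB}. From expansion on a set of positive volume they construct measures which are absolutely continuous along discs inside unstable manifolds, and they deduce a form of Viana's conjecture \cite{Vi}. Such measures need not be physical, as $A\times\mathrm{id}$ shows. Our Proposition \ref{P_curves} is a one dimensional version of the constructions in \cite{Bu,BB}, and we claim no novelty for it.

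{\em Partial hyperbolicity.} Measures as in Theorem \ref{T_Gibbs} go back to Pesin and Sinai \cite{PS}. For their rigidity under non-integrability conditions, see \cite{BEFR}. Physical measures were obtained in \cite{BV,ABV} under sign conditions on the central exponents. Tsujii removed such conditions for generic partially hyperbolic endomorphisms of surfaces \cite{Ts}. The idea that a neutral direction is harmless, because typical perturbations smooth measures along it, is his. Our way of obtaining the smoothing is different, and needs no invariant cones.

{\em Dimension.} Ledrappier proved that the Lyapunov dimension is an upper bound for the dimension \cite{Le}. Ledrappier and Young proved equality for compositions of independent random maps \cite{LY2}. In Theorem \ref{T_KY} one map is chosen and then iterated.

{\em Typical diffeomorphisms.} Kaloshin and Hunt used infinite dimensional families of perturbations, acting at non-recurrent points of an orbit, to count periodic points \cite{KH}. We use this device too. Berger showed that infinitely many sinks can coexist for all parameters of locally generic families \cite{Be}. This is one reason to restrict attention to positive exponents.

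\subsection{Overview of the proof}
In part 1 we start from a smooth curve which is expanded on a set of positive length. We obtain an ergodic measure which is absolutely continuous along curves.

Part 2 contains the probabilistic estimates. They must hold for {\em all} relevant curves at once, and these curves depend on $\omega$. But a curve of unit size is the image of an exponentially short one, which is a polynomial up to a negligible error. There are only $e^{O(n)}$ polynomials to consider, so it is enough to obtain failure probabilities such as $e^{-n^2/2}$. There are two main estimates.
\begin{itemize}
\item[(A)] The $n$--th image of an expanded curve is no more concentrated than the images of volume, up to a factor $e^{n^{2/3}}$ (Lemma \ref{L_target}). This gives Theorems \ref{T_KY} and \ref{T_Gibbs}.
\item[(B)] If the curve is displaced by a small amount $\rho$, then the distribution of its $n$--th image does not change, even at scales much finer than $\rho$ (Proposition \ref{P_move}). The reason is that the curve crosses many sites, whose variables displace its pieces independently. By (A) the images of these pieces overlap heavily, so a law of large numbers applies.
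\end{itemize}

In part 3 we iterate (B) along a geometric sequence of times. The outcome is that the length of the part of a curve which lies in a basin cannot drop under small perturbations of the curve. This replaces the absolute continuity of the stable lamination, which is not enough when some exponents vanish.

Part 4 contains the proofs of three routine lemmas.

\subsection{Notational conventions and standard facts}\label{S_not}
Distances are measured in $\R^D$, and $f$ is extended to a neighborhood of $M$ by $f\circ\Pi$. A {\em curve} is a $C^\infty$ map $\g:[0,1]\to M$, and $f^t\g:=f^t\circ\g$. For an interval $I$, $\g_I$ is the restriction of $\g$ to $I$, reparametrized affinely by $[0,1]$. Lebesgue measure on $[0,1]$ is denoted by $|\cdot|$. The Bowen ball $B_N(x,\eta)$ consists of all $y$ with $|f^ty-f^tx|<\eta$ for $0\leq t<N$. A time $t$ is {\em $\varrho$--isolated} in an orbit segment $(x_{t'})$ if $|x_t-x_{t'}|\geq\varrho$ for all $t'\neq t$. Constants $C,c>0$ may depend on fixed parameters, but not on $n$ or $N$. In \S\S\ref{S_target},\,\ref{S_source},\,\ref{S_move} they do not depend on $\omega$ either.

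Fix $R\geq1$ such that $f^{\pm1}$ are $e^R$--Lipschitz for all $\omega$. Then $\|D^2f^t\|\leq Ce^{3Rt}$. So the $t$--th iterate multiplies the $C^1$ distance between curves of bounded speed by at most $Ce^{3Rt}$. The logarithms of the singular values of $Df^t(x)$, and $\log|Df^t(x)v|$ for unit $v$, are $Ce^{4Rt}$--Lipschitz functions.

Given $r\geq2$, call $\g$ {\em $n$--flat} if $|\g^{(m)}|\leq1$ for $1\leq m\leq r$ and $|\g^{(r)}|\leq e^{-40Rn}$. Let $\mathscr P_n$ be the set of polynomial maps $P$ of degree less than $r$, from $[0,1]$ to a fixed compact tubular neighborhood of $M$, with coefficients in $e^{-40Rn}\Z^D$. Then $\#\mathscr P_n\leq e^{Cn}$, and the curves $\Pi P$ form a $C^\infty$ bounded family. By Taylor's theorem, an $n$--flat curve is within $Ce^{-40Rn}$ in $C^1$ of some $P\in\mathscr P_n$, and hence of $\Pi P$.

We use the following known results.

\step{Yomdin's inequality} \cite{Yo,Gr}. For every $\e>0$ there is $\eta=\eta(\e)>0$ such that, uniformly in $\omega$, in $x,p\in M$, $N\geq0$, $0<\rho\leq1$, and in $\Sigma:[0,1]^j\to M$ ($j\leq d$) from a $C^\infty$ bounded family,
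\begin{equation}\label{e_Y}
\int_{\Sigma^{-1}(B_N(x,\eta)\cap f^{-N}B(p,\rho))}\Jac(f^N\Sigma)\leq Ce^{\e N/2}\rho^{\,j-\e}.
\end{equation}
Indeed, for large $l$ the reparametrization lemma covers $\Sigma^{-1}B_N(x,\eta)$ by $Ce^{\e N/2}$ charts in which $f^N\Sigma$ is $C^l$ bounded. One more application covers the preimage of $B(p,\rho)$ in each chart by $C\rho^{-j/l}$ charts in which the derivative is at most $\rho$. Covering $M$ by unit balls gives the same bound without $B(p,\rho)$.

\step{The Ledrappier--Young formulas} \cite{LY1}. For an ergodic $\mu$ there are $\delta_i\in[0,1]$, equal to one if $\la_i=0$, such that $h_\mu(f)=\sum_{\la_i>0}\delta_i\la_i=\sum_{\la_i<0}\delta_i|\la_i|$ and the upper pointwise dimension of $\mu$ is a.e.\ at most $\sum\delta_i$. If $h_\mu(f)=\sum_{\la_i>0}\la_i>0$, then $\mu$ is an SRB measure.

\step{Concentration inequalities} \cite{BLM}. Let $Z$ be a function of independent variables $\omega_Q$, and let $Z^Q$ be obtained by resampling $\omega_Q$. Then $\Var Z\leq\sum_Q\E(Z-Z^Q)_+^2$ (Efron--Stein). If always $|Z-Z^Q|\leq c_Q$, then $|Z-\E Z|>t$ with probability at most $2\exp(-2t^2/\sum c_Q^2)$ (McDiarmid).

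\medskip
The next lemma is proved in the appendix.

\begin{lem}\label{L_rec}
Let $\Omega(n_0)$ be the set of $x$ such that $|f^px-x|\geq e^{-\sqrt n}$ for all $n\geq n_0$ and $0<|p|\leq2n$. If $\mu$ is ergodic and $h_\mu(f)>0$, then $\mu(\Omega(n_0))\to1$ as $n_0\to\infty$.
\end{lem}

For such $\mu$, a point $x$ is {\em typical} if it belongs to some $\Omega(n_0)$, if it satisfies the ergodic theorem in both time directions for continuous functions and for the countably many sets used below, and if it is Oseledets regular. Regularity implies that for every $\e>0$, all large $n$, and $|t|,|t'|\leq3n$, the Oseledets spaces at $f^{t'}x$ make angles at least $e^{-\e n}$, and $Df^{t-t'}$ multiplies lengths in the space of exponent $\la_i$ by $e^{\la_i(t-t')\pm\e n}$. Almost every point is typical.

\part{Measures which carry curves}

\section{Unstable curves}
In this section $f$ is any $C^\infty$ diffeomorphism.

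\begin{defi}
A curve $\s$ is {\em unstable} if there are $\kappa,C_m>0$ such that
\begin{equation}\label{e_unst}
|(f^{-t}\s)^{(m)}|\leq C_me^{-\kappa mt}\qquad(m\geq1,\ t\geq0).
\end{equation}
An {\em unstable family} $\K$ is the set of all curves which satisfy $(\ref{e_unst})$ and $\sup|\s'|\geq c$, for one choice of $\kappa,C_m,c>0$. For a finite measure $\Theta$ on $\K$, put $\overline\Theta:=\int\s_*\Leb\,d\Theta(\s)$. An ergodic measure $\mu$ {\em carries curves} if $\overline\Theta\ll\mu$ for some $\K$ and some $\Theta\neq0$.
\end{defi}
\noindent
Unstable families are compact in the $C^\infty$ topology.

\begin{prop}\label{P_curves}
For every $\chi>0$ there are an unstable family $\K$ and $c_0>0$ with the following property. Let $\g$ be a curve, and suppose that $\limsup\frac1n\log|(f^n\g)'(s)|>\chi$ on a Borel set $W$ with $|W|>0$. Then there are an invariant probability measure $\mu$ and a measure $\Theta$ on $\K$ such that:
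\begin{enumerate}
\item $\Theta(\K)\geq c_0$ and $\overline\Theta\leq\mu$;
\item every $\s\in\supp\Theta$ is a $C^\infty$ limit of curves $(f^{t_i}\g)_{I_i}$ with $|W\cap I_i|/|I_i|\to1$;
\item if $\g(W)\subset\Bas(\nu)$ for some invariant measure $\nu$, then $\mu=\nu$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix an integer $r\geq\max\{2,4R/\chi\}$ and then a large integer $q$. Put $g:=f^q$ and $\kappa_1:=\chi q/2$, so that $\kappa_1r\geq2Rq$. Call a curve {\em small} if $|\s^{(m)}|\leq\e$ for $1\leq m\leq r$. We take $\e<1$ so small that $|(g\s)^{(m)}|\leq2e^{Rq}\e$ for small $\s$ and $1\leq m\leq r$. After passing to a subinterval, $\g$ is small.

\step{Step 1. Subdivision.} Let $I_0(s):=[0,1]$. Let $I_t(s)$ be the largest dyadic interval with $s\in I_t(s)\subset I_{t-1}(s)$ for which $\s_{t,s}:=(g^t\g)_{I_t(s)}$ is small. The numbers $b_t:=-\log|I_t(s)|$ satisfy $0\leq b_t-b_{t-1}\leq Rq+2$. Call $t\geq1$ {\em hyperbolic} for $s$ if $b_t-b_{t'}\geq\kappa_1(t-t')$ for all $0\leq t'<t$. The interval $I_t(s)$, and whether $t$ is hyperbolic, are the same for all points of $I_t(s)$.

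\step{Step 2. Geometry at a hyperbolic time $t$.} By definition, $|(g^{-k}\s_{t,s})^{(m)}|\leq\e e^{-\kappa_1km}$ for $m\leq r$ and $k\leq t$. For $m>r$, the $m$--th derivative of $g\s$ is $Dg\,\s^{(m)}$ plus products of lower derivatives of total order $m$. Induction on $m$ therefore gives
\begin{align*}
|(g^{-k}\s_{t,s})^{(m)}|&\leq e^{Rq(t-k)}e^{-\kappa_1tm}\sup|\g^{(m)}|+C\sum_{k'>k}e^{Rq(k'-k)}e^{-\kappa_1k'm}\\
&\leq C_me^{-\kappa_1km}.
\end{align*}
Thus the curves $\s_{t,s}$ form a $C^\infty$ precompact set, and their limits as $t\to\infty$ satisfy these bounds for all $k\geq0$. For a limit curve we can repeat the induction with $t=\infty$. The first term then disappears, and we get constants $C_m$ which do not depend on $\g$.

The dyadic parent $I$ of $I_t(s)$ is contained in $I_{t-1}(s)$, so $(g^t\g)_I$ is not small. Its $r$--th derivative is at most $2e^{Rq}(2e^{-\kappa_1})^r\e\leq2^{r+1}e^{-Rq}\e$. By Taylor's theorem and the equivalence of norms on polynomials, its derivatives of order $1,\dots,r$ are bounded by $C(r)(\sup|\s_{t,s}'|+e^{-Rq}\e)$. For large $q$ this forces $\sup|\s_{t,s}'|\geq c(r)\e$. So the limit curves lie in an unstable family $\K$ which depends only on $f$ and $\chi$.

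\step{Step 3. The measures.} By Egorov's theorem there is $W'\subset W$ of positive measure on which the density of $W$ in small dyadic intervals tends to one uniformly. In case (3) we also ask for uniform convergence of the empirical measures.

Since $|I_T(s)|\,|(g^T\g)'(s)|\leq1$, every $s\in W'$ belongs to $W_T:=\{s\in W':b_T\geq2\kappa_1T\}$ for infinitely many $T$. By the Borel--Cantelli lemma, $|W_T|\geq T^{-2}$ along a sequence $T\to\infty$. By the Pliss lemma, a definite proportion of the times $t\leq T$ are hyperbolic for each $s\in W_T$.

Choose $s$ uniformly in $W_T$ and $t$ uniformly in $\{1,\dots,T\}$. Let $u\in[0,1]$ be the relative position of $s$ in $I_t(s)$. Along a subsequence, the law of $g^t\g(s)$ converges to a $g$--invariant measure $\mu_1$. We may also assume that the law of $(\s_{t,s},u)$, restricted to the event that $t$ is hyperbolic, converges to a measure on $\K\times[0,1]$. The image of this limit under $(\s,u)\mapsto\s(u)$ is at most $\mu_1$.

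We claim that the limit is a product $\Theta_1\times\Leb$. Fix $l$. For a dyadic interval $I$, let $\Delta(I)$ be the relative entropy, with respect to the uniform law, of the next $l$ binary digits of $s$ given $s\in I$. By the chain rule, the expectation of $\sum_{I\ni s}\Delta(I)$ is at most $l\log(1/|W_T|)\leq2l\log T$. Different hyperbolic times have different intervals. So the expectation of $\Delta(I_t(s))$ on the event that $t$ is hyperbolic is at most $2l(\log T)/T$. By Pinsker's inequality, the first $l$ digits of $u$ are asymptotically uniform and independent of $\s_{t,s}$. This proves the claim.

Take $\Theta:=\Theta_1/q$ and $\mu:=\frac1q\sum_{i<q}f^i_*\mu_1$. Properties (1)--(3) follow from the construction and the choice of $W'$.
\end{proof}

\begin{lem}\label{L_erg}
Suppose $\Theta\neq0$ and $\overline\Theta\ll\mu$, where $\mu$ is invariant. Then there are an ergodic measure $\nu$ and $\Theta'\neq0$ with $\supp\Theta'\subset\supp\Theta$ and $\overline{\Theta'}\ll\nu$. Every ergodic measure which carries curves has positive entropy.
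\end{lem}
\begin{proof}
The ergodic component $\mu_x$ of $\mu$ is the limit of the backward empirical measures of $x$. By (\ref{e_unst}), this limit is constant along each curve in $\K$. Disintegrate $\Theta$ over the value $\nu$ of the limit, into measures $\Theta_\nu$. The $\overline{\Theta_\nu}$ are the conditional measures of $\overline\Theta$ for the map $x\mapsto\mu_x$. Since $\overline\Theta\ll\mu$, almost all of them satisfy $\overline{\Theta_\nu}\ll\nu$.

Now let $\overline\Theta\ll\nu$ with $\nu$ ergodic. If $\s(s)$ is Oseledets regular, then by (\ref{e_unst}) the vector $\s'(s)$ lies in the sum of the Oseledets spaces with exponents at least $\kappa$. So on a set of pairs $(\s,s)$ of positive measure, $|(f^N\s)'(s)|\geq e^{\kappa N/2}$ for all $N\geq N_0$. By (\ref{e_Y}), for small $\eta$, the pairs in this set with $\s(s)\in B_N(x,\eta)$ have measure at most $Ce^{-\kappa N/4}$. Hence a union of $e^{\kappa N/8}$ such balls misses a set whose $\nu$--measure is bounded below. By Katok's entropy formula \cite[Theorem 1.1]{Ka}, $h_\nu(f)>0$.
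\end{proof}

\part{Almost sure estimates along curves}

\section{The mass which a curve sends to a target}\label{S_target}
A random Borel set $T\subset M$ is {\em $k$--local} if whether $y\in T$ is decided by $y$ and the germs of $f$ at $y,fy,\dots,f^{k-1}y$.

\begin{lem}\label{L_target}
Fix $0<\e<1$, $\eta=\eta(\e)$, and a $C^\infty$ bounded family of curves. The following holds for all large $N$. Let $\g$ be a non-random curve in the family, let $H\geq1$, and let $T_i$ $(1\leq i\leq N)$ be $(N-i)$--local sets. Let $V$ be a random variable such that for each $i$,
$$
\vol(T_i)\leq V\qquad\text{or}\qquad\sup_x\vol\bigl(T_i\cap B_{N-i}(x,\eta)\bigr)\leq e^{-2Rd\e N}V.
$$
Let $S$ be the set of all $s$ such that, with $x_t:=f^t\g(s)$:
\begin{enumerate}
\item $x_i\in T_i$ for $1\leq i\leq N$, and $|(f^N\g)'(s)|\geq H$;
\item all but at most $\e N$ of the times $t<N$ are $\frac12e^{-\sqrt N}$--isolated in $x_0,\dots,x_N$.
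\end{enumerate}
Then with probability at least $1-e^{-N^2}$,
$$
|S|\leq e^{N^{2/3}}V+e^{3Rd\e N}/H .
$$
\end{lem}
\begin{proof}
We estimate the moment of order $N^3$ of $|S|$, using the sites of level $k:=\lceil2\sqrt N\rceil$. Their cubes have diameter $\varrho\leq Ce^{-1.3\sqrt N}$. We may assume that $V\leq\vol(M)$, and that $H\leq e^{2RN}$, since otherwise $S$ is empty.

\step{Step 1. Orbits which stay near a finite set.} For $Z\subset M$ with $\#Z\leq N^4$ and $l\leq N$, let $\mathscr N_l(Z)$ be the set of $y$ such that $\dist(f^ty,Z)\leq\varrho$ for all but at most $\e N$ of the times $0\leq t<l$. We claim that $\mathscr N_l(Z)$ is covered by $e^{2Rd\e N}$ balls $B_l(\cdot,\eta)$.

Divide time into blocks of length $p:=\lfloor\sqrt N/R\rfloor$. Suppose the orbit is $\varrho$--close to $Z$ at some time in a block. This time and the point of $Z$ determine the orbit in the block up to $\varrho e^{Rp}<\eta/4$. There are at most $\e N/p+1$ other blocks. In each of them, one of $Ce^{Rdp}$ choices determines the orbit up to $\eta/4$. The total number of choices is at most
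$$
(pN^4+1)^{N/p+1}(Ce^{Rdp})^{\e N/p+1}=e^{Rd\e N+o(N)},
$$
which proves the claim. With (\ref{e_Y}) it gives, for every $\omega$ and $Z$,
\begin{gather}
\vol\bigl(T_i\cap\mathscr N_{N-i}(Z)\bigr)\leq V,\label{e_V}\\
\bigl|\{s:\g(s)\in\mathscr N_N(Z),\ |(f^N\g)'(s)|\geq H\}\bigr|\leq\frac{e^{3Rd\e N}}{10H}=:\theta .\label{e_stale}
\end{gather}

\step{Step 2. Fresh times.} Let $s_a\in S$ for $1\leq a\leq N^3$, and write $x^a_t:=f^t\g(s_a)$. ``Orbit $a$'' means the points $x^a_t$ with $t<N$. Let $Z_a$ be the union of the orbits $b<a$. Call $t<N$ {\em fresh} for $a$ if it is isolated as in (2) and $\dist(x^a_t,Z_a)>\varrho$.

If $a$ has no fresh time, then $\g(s_a)\in\mathscr N_N(Z_a)$. Otherwise let $i_a$ be its last fresh time. Choose a site $Q_a$ of level $k$ whose bump function equals one at $x^a_{i_a}$. The orbits $b<a$ avoid $S_{Q_a}$, and orbit $a$ visits it only at time $i_a$. Since no later time is fresh, $x^a_{i_a+1}\in\mathscr N_{N-i_a-1}(Z_a)$.

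A {\em scheme} is a choice, for each $a$, of either a pair $(i_a,Q_a)$ or the symbol ``none''. Fix a scheme and a number $v>0$. If $a$ has a pair, let $Y_a$ be the set of $y\in T_{i_a+1}\cap\mathscr N_{N-i_a-1}(Z_a)$ such that $f^ty$ avoids the cubes $S_{Q_b}$, $b\geq a$, for $0\leq t<N-i_a-1$. Let $F_a$ be the following condition on $(\omega,s_1,\dots,s_a)$: orbit $a$ avoids the cubes $S_{Q_b}$ with $b>a$, and
\begin{itemize}
\item if $a$ has no pair, then $s_a$ belongs to the set in (\ref{e_stale}) with $Z=Z_a$;
\item if $a$ has a pair, then $x^a_t\notin S_{Q_a}$ for $t<i_a$, the bump function of $Q_a$ equals one at $x^a_{i_a}$, $x^a_{i_a+1}\in Y_a$, and $\vol(Y_a)\leq v$.
\end{itemize}
By the previous paragraph and (\ref{e_V}), if $V\leq v$ and all $s_a\in S$, then $F_1,\dots,F_{N^3}$ hold for some scheme.

\step{Step 3. Integration.} An orbit segment which avoids $S_Q$ does not depend on $\omega_Q$, and neither do the germs of $f$ along it. So $F_1\cap\dots\cap F_{a-1}$ does not depend on the variables $u_{Q_b}$ with $b\geq a$. On this event, $Z_a$ and $Y_a$ do not depend on them either.

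We integrate in decreasing order of $a$. If $a$ has no pair, we integrate over $s_a$, and (\ref{e_stale}) gives a factor $\theta$. If $a$ has a pair, we integrate over $u_{Q_a}$. The point $x^a_{i_a}$ does not depend on this variable, and $x^a_{i_a+1}=\Pi(\mathrm{const}+k^{-k}u_{Q_a})$. So $x^a_{i_a+1}$ has conditional density at most $Ck^{kd}$, and we get a factor $Ck^{kd}v$. There are at most $CN2^{kD}$ possible pairs. Summing over schemes,
$$
\E\bigl(|S|^{N^3}1_{\{V\leq v\}}\bigr)\leq\bigl(CN2^{kD}k^{kd}v+\theta\bigr)^{N^3}\leq\bigl(e^{N^{3/5}}v+\theta\bigr)^{N^3}.
$$
By Markov's inequality, the probability that $V\leq v$ and $|S|>e(e^{N^{3/5}}v+\theta)$ is at most $e^{-N^3}$. Apply this to $v=2^i\theta e^{-N^{3/5}}$, $i\geq0$, up to the first value which exceeds $\vol(M)$. There are $O(N)$ such values. Using the least one with $v\geq V$, we obtain the lemma.
\end{proof}

\section{The dimension formula}

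\begin{prop}\label{P_dim}
Almost surely, every ergodic measure which carries curves is an SRB measure and satisfies $(\ref{e_KY})$.
\end{prop}
\begin{proof}
\step{Step 1. An almost sure estimate.} Fix integers $r$ and $1\leq j\leq d$, and rational numbers $\kappa>0$, $0<\e<1$, and $a_l$, where $l$ ranges over $\{j,j+1\}\cap[1,d]$. Let $\rho=e^{-i}$ with $1\leq i\leq N$, and let $p$ belong to a fixed $\rho$--net of $M$. Put
$$
T_{N-k}:=\bigl\{y:\ f^ky\in B(p,3\rho),\ \|{\textstyle\bigwedge^l}Df^k(y)\|\geq e^{a_lk-3\e N}\text{ for each }l\bigr\}.
$$
This set is $k$--local. In a chart, $\|\bigwedge^lDf^k\|$ is at most a constant times the largest Jacobian of $f^k$ along a coordinate $l$--plane. Apply (\ref{e_Y}) to these planes and use Fubini's theorem. This gives
\begin{equation}\label{e_tube}
\vol\bigl(T_{N-k}\cap B_k(x,\eta)\bigr)\leq Ce^{4\e N}\min_l\rho^{\,l-\e}e^{-a_lk}.
\end{equation}
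Let $V$ be $e^{2Rd\e N}$ times the maximum of the right side over $0\leq k<N$, and let $H:=e^{\kappa N/5}$. There are $e^{O(N)}$ choices of $\rho$, $p$, and $P\in\mathscr P_N$. So almost surely, for all large $N$, the conclusion of Lemma \ref{L_target} holds for all of them, with $\g=\Pi P$. We fix $\omega$ for which this is true for all values of the parameters.

\step{Step 2. The lower bound.} Let $\overline\Theta\ll\mu$, where the unstable family has a rational rate $\kappa$. Take $r\geq100R/\kappa$, $j$ as in the definition of $\dim_L\mu$, and $|a_l-\Lambda_l|\leq\e$. If $j<d$, write $\dim_L\mu=j+\alpha$, so that $(1-\alpha)\Lambda_j+\alpha\Lambda_{j+1}=0$. Bound the minimum in (\ref{e_tube}) by the geometric mean with weights $1-\alpha$ and $\alpha$. If $j=d$, use $\Lambda_d\geq0$. In both cases
$$
V\leq Ce^{(2Rd+5)\e N}\rho^{\dim_L\mu-\e}.
$$

Let $\m$ be the image under $(\s,s)\mapsto\s(s)$ of the restriction of $\Theta\times\Leb$ to $\{|\s'(s)|\geq c/2\}$. Then $0\neq\m\ll\mu$, so $\mu|_Y\leq C\m$ for some set $Y$ with $\mu(Y)>0$. By Lemma \ref{L_erg}, $h_\mu(f)>0$. A typical point $x$ therefore has the following properties for all large $t$, where $N:=2t$:
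\begin{itemize}
\item[(a)] $f^{-t'}x\in Y$ for some $t'\in[t,2t]$;
\item[(b)] $\|\bigwedge^lDf^k(f^{-k}x)\|\geq e^{\Lambda_lk-\e N}$ for all $k\leq N$ and all $l$;
\item[(c)] all but $\e N$ of the times are $e^{-\sqrt N}$--isolated in $f^{-N}x,\dots,x$;
\item[(d)] $Df^t$ expands by at least $e^{\kappa t/2}$ every vector at $f^{-t}x$ in the sum of the Oseledets spaces with exponents at least $\kappa$.
\end{itemize}
Let $G$ be the set of typical points for which (a)--(d) hold for all $t\geq t_0$.

Fix $x$ and $\rho=e^{-i}$, and choose $p$ in the net with $|p-x|\leq\rho$. Let $t\geq i$ be large and $\s\in\K$. By (\ref{e_unst}), $f^{-t}\s$ is $N$--flat. Let $\Pi P$ be its polynomial approximation. Suppose $|\s'(s)|\geq c/2$ and $f^t\s(s)\in G\cap B(x,\rho)$. Then (b)--(d) and the estimates of \S\ref{S_not} show that $s$ belongs to the set $S$ of $\Pi P$. Integrating over $\s$,
$$
\m\bigl(f^{-t}(G\cap B(x,\rho))\bigr)\leq C\bigl(e^{N^{2/3}}V+e^{3Rd\e N-\kappa N/5}\bigr).
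$$
Put $t_1:=\lceil(1+5d/\kappa)i\rceil$. For $t\in[t_1,2t_1]$ we have $e^{-\kappa N/5}\leq\rho^{2d}$ and $N=O(i)$. By (a), for small $\rho$,
$$
\mu\bigl(G\cap B(x,\rho)\bigr)\leq C\sum_{t=t_1}^{2t_1}\m\bigl(f^{-t}(G\cap B(x,\rho))\bigr)\leq\rho^{\dim_L\mu-C'\e},
$$
where $C'$ depends only on $R,d,\kappa$. By the Besicovitch density theorem, the lower pointwise dimension of $\mu$ is at least $\dim_L\mu-C'\e$ a.e.\ in $G$. Let $t_0\to\infty$ and then $\e\to0$. The lower pointwise dimension is a.e.\ at least $\dim_L\mu$.

\step{Step 3. The upper bound.} The Ledrappier--Young numbers satisfy $\sum\delta_i\la_i=0$. If $j<d$, then
$$
\sum_i\delta_i=\sum_i\delta_i\Bigl(1+\frac{\la_i}{|\la_{j+1}|}\Bigr)\leq\sum_{i\leq j}\Bigl(1+\frac{\la_i}{|\la_{j+1}|}\Bigr)=\dim_L\mu .
$$
If $j=d$, the same bound is trivial. With Step 2 this proves (\ref{e_KY}), and it shows that equality holds. Equality forces $\delta_i=1$ whenever $\la_i>0$. So $\mu$ is an SRB measure.
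\end{proof}

\section{Resampling along a curve}\label{S_source}

\subsection{Sources}
Given $n$, put $k:=\lceil n^{3/4}\rceil$ and $\ell:=2^{-k}$. A {\em source} is a triple $(\g,\tau,O)$, where $\g=\Pi P$ with $P\in\mathscr P_n$, $1\leq\tau\leq n$, and $O\subset\R^D$ is an open ball of radius $\ell^{1/3}$ centered in a fixed $\ell$--net of $M$. There are $e^{O(n)}$ sources. Write $\Gamma:=f^\tau\g$. The source is {\em valid} for $\omega$ if
\begin{itemize}
\item $f^t\g$ avoids $O$ for $0\leq t<\tau$;
\item $\Gamma$ lies in the ball concentric with $O$ of half the radius;
\item $|\Gamma(s)-\Gamma(s')|\geq\ell^{2/3}|s-s'|$ for all $s,s'$.
\end{itemize}

Let $\mathscr Q$ be the set of sites of level $k$ whose cubes lie in $O$. Let $\E'$ denote expectation over $(\omega_Q)_{Q\in\mathscr Q}$, with the other variables fixed. Validity does not depend on the variables in $\mathscr Q$, and for a valid source neither does $\Gamma$.

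The sets $J_Q:=\Gamma^{-1}(S_Q)$ have diameter at most $C\ell^{1/3}$ and bounded overlap, so $\sum|J_Q|^2\leq C\ell^{1/3}$. Suppose a random variable $Z$ changes by at most $2|J_Q|$ when $\omega_Q$ is changed. By McDiarmid's inequality,
\begin{equation}\label{e_Mc}
|Z-\E'Z|\leq\ell^{1/8}\quad\text{with conditional probability at least }1-e^{-n^2}.
\end{equation}

\subsection{Unstable curves point in the fastest direction}

\begin{lem}\label{L_top}
Almost surely the following holds. Let $\s$ be an unstable curve and $\mu$ an ergodic measure with positive entropy. For a.e.\ $s$ such that $\s(s)$ is typical for $\mu$ and $\s'(s)\neq0$, we have $\frac1n\log|(f^n\s)'(s)|\to\la_1(\mu)$.
\end{lem}
\begin{proof}
Fix $r$ and a rational $0<\e<1$. For a valid source with $\tau=n$, write $x_t=f^t\g(s)$, and let $e(s)$ be the unit tangent vector to $\Gamma$. Let $Z$ be the measure of the set of $s$ such that
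$$
x_t\notin O\ \ (n<t\leq2n)\qquad\text{and}\qquad|Df^n(x_n)e(s)|\leq e^{-\e n}\|Df^{n-1}(x_{n+1})\|.
$$
Changing $\omega_Q$ affects this condition only for $s\in J_Q$.

Fix $s$, and a site $Q=(k,z)$ whose bump function equals one near $x_n$. Fix all other variables. Replace $(u_Q,B_Q)$ by $(y,B_Q)$, where $y:=u_Q+2^kB_Q(x_n-z)$; this preserves Lebesgue measure. The value of $y$ determines $x_{n+1}$ and whether the orbit returns to $O$. If it does not return, $y$ also determines $Df^{n-1}(x_{n+1})$. For fixed $y$,
$$
Df(x_n)e(s)=\mathrm{const}+2^kk^{-k}D\Pi(F(x_n))B_Qe(s).
$$
So the inequality confines $B_Q$ to a slab of width $Ck^ke^{-\e n}$, and $\E'Z\leq\ell$. By (\ref{e_Mc}), almost surely $Z\leq2\ell^{1/8}$ for all large $n$ and all valid sources with $\tau=n$.

Now let $\s$ be unstable, and take $r$ so large that $f^{-n}\s$ is $n$--flat for large $n$. Let $W_n$ be the set of $s$ such that $|\s'(s)|\geq1/n$, $|f^p\s(s)-\s(s)|\geq e^{-\sqrt n}$ for $0<|p|\leq n$, and
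$$
|(f^n\s)'(s)|\leq e^{-2\e n}\|Df^n(\s(s))\|\,|\s'(s)|.
$$
Divide $[0,1]$ into equal intervals $I$ of length between $\ell^{1/2}$ and $2\ell^{1/2}$, and suppose $I$ meets $W_n$. Then $|\s_I''|\leq C\ell$, the speed of $\s_I$ is at least $\ell^{1/2}/n$ at some point, and all the curves $f^{-t}\s_I$ have length at most $C\ell^{1/2}$. So the polynomial approximation of $f^{-n}\s_I$ gives a valid source, and the points of $W_n\cap I$ are counted by its $Z$. Thus $|W_n|\leq2\ell^{1/8}$, which is summable in $n$. The lemma follows from the Borel--Cantelli lemma.
\end{proof}

\section{Displacing a curve does not change its future}\label{S_move}
Fix rational numbers $0<\la\leq R$, $0<\xi\leq\la/100$, $0<\beta\leq\la/(100R)$, and an integer $r\geq40R/(\la\beta)$. We consider large $n$ for which $L:=\beta n$ is an integer.

\subsection{Weights}
The {\em profile} of $x$ consists of the points $x_t=f^tx$, $0\leq t\leq2n$, and the compact set of {\em growth sequences} $\zeta_t=\log|Df^t(x)v|$, $0\leq t\leq2n$, where $|v|=1$. An abstract profile is any sequence of $2n+1$ points of $M$ together with any compact set of real sequences with $\zeta_0=0$. We compare profiles using the sup distance for the points, and the Hausdorff distance in the sup norm for the sets of sequences. Call $\zeta$ {\em fast} if $\zeta_L\geq(\la-3\xi)L$.

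Fix once and for all a dense sequence of probability measures on $M$. Let $\nu$ be one of its first $n$ terms, and let $\delta\in\{1,\frac12,\dots,\frac1n\}$. For $3L\leq\tau\leq4L$, a profile is {\em $\tau$--good} if:
\begin{itemize}
\item[(G1)] every $\zeta$ satisfies $\zeta_t-\zeta_{t'}\leq\la(t-t')+\xi L$ for $t'\leq t\leq2n$;
\item[(G2)] every fast $\zeta$ satisfies $\zeta_t\geq\la t-4\xi L$ for $t\leq2n$;
\item[(G3)] for $t'\leq t\leq\tau$, every $\zeta$ satisfies $\zeta_t-\zeta_{t'}\leq\la(t-t')+\frac\la{10}(\tau-t')+\log n$, and every fast $\zeta$ satisfies $\zeta_t-\zeta_\tau\leq-\frac9{10}\la(\tau-t)+\log n$;
\item[(G4)] the time $\tau$, and all but at most $\la n/(10Rd)$ of the times $t<n$, are $e^{-\sqrt n}$--isolated in $x_0,\dots,x_{2n}$;
\item[(G5)] $|\sum_{i<t}\psi(x_i)-t\int\psi\,d\nu|\leq\delta n$ for all $t\leq n$ and all $1$--Lipschitz $\psi$.
\end{itemize}
The set of $\tau$--good abstract profiles does not depend on $\omega$. Let $d_\tau(x)$ be the distance from the profile of $x$ to this set, and put
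$$
\iota_\tau:=\max\{0,1-e^{n^{2/3}}d_\tau\},\qquad w_\tau:=\iota_\tau\prod_{3L\leq\tau'<\tau}(1-\iota_{\tau'}),\qquad w:=\sum_\tau w_\tau .
$$
Then $0\leq w\leq1$, and $w(x)=1$ if the profile of $x$ is $\tau$--good for some $\tau$. The functions $w_\tau$ and $w$ are $ne^{n^{2/3}}$--Lipschitz in the profile, hence $e^{9Rn}$--Lipschitz in $x$.

Call $\zeta$ {\em very fast} if $\zeta_L\geq(\la-\frac52\xi)L$. A profile within $2e^{-n^{2/3}}$ of a $\tau$--good one satisfies (G1)--(G5) in {\em relaxed form}. This means that ``fast'' is replaced by ``very fast'', and $\xi L$, $4\xi L$, $\log n$, $e^{-\sqrt n}$, $\delta$ by $2\xi L$, $5\xi L$, $\log2n$, $\frac12e^{-\sqrt n}$, $2\delta$. In particular the relaxed form holds if $w_\tau(x)>0$.

\begin{defi}
An {\em $n$--curve} is a curve $\g$ such that, on all of $[0,1]$,
$$
|\g^{(m)}|\leq e^{-m(2\la-\xi)L}\quad(1\leq m\leq r)\qquad\text{and}\qquad|(f^L\g)'|\geq e^{-(\la+\xi)L}.
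$$
\end{defi}

An $n$--curve is $n$--flat, and its tangent vectors are very fast. If $w(\g(s))>0$, then the relaxed (G1) and (G2) give, for $t\leq2n$,
\begin{equation}\label{e_growth}
|\g'(s)|\geq e^{-(2\la+3\xi)L},\qquad e^{\la t-5\xi L}\leq\frac{|(f^t\g)'(s)|}{|\g'(s)|}\leq e^{\la t+2\xi L}.
\end{equation}

We need a standard distortion estimate, which is proved in the appendix.

\begin{lem}\label{L_dist}
The following holds for all $K\geq K_0(\la,r)$ and $0\leq\e\leq\la/10$. Let $\g$ be a curve, $x_t=f^t\g(s)$, and $\alpha:=|(f^T\g)'(s)|>0$. Suppose that for $0\leq t'\leq t\leq T$:
\begin{itemize}
\item[(a)] $|\g^{(m)}|\leq(K\alpha e^{-(\la-\e)T})^m$ on $[0,1]$, for $2\leq m\leq r$;
\item[(b)] $|(f^t\g)'(s)|\leq K\alpha e^{-(\la-\e)(T-t)}$;
\item[(c)] $\|Df^{t-t'}(x_{t'})\|\leq Ke^{\la(t-t')+\e(T-t')}$.
\end{itemize}
If $\alpha|s'-s|\leq K^{-9}$, then $|(f^T\g)'(s')-(f^T\g)'(s)|\leq\alpha/2$, and
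$$
|(f^t\g)^{(m)}(s')|\leq\bigl(K^4\alpha e^{-(\la-2\e)(T-t)}\bigr)^m\qquad(1\leq m\leq r,\ 0\leq t\leq T).
$$
\end{lem}

\subsection{The main estimate}

\begin{prop}\label{P_move}
Almost surely the following holds for all large $n$ and all $\nu,\delta$. Let $\g$ be an $n$--curve, let $\Psi:M\to[0,1]$ be $e^{\la n/(8d)}$--Lipschitz, and put $\Phi:=w\cdot(\Psi\circ f^n)$. Then for every $v\in\R^D$ with $|v|\leq e^{-40RL}$,
$$
\Bigl|\int_0^1\Phi(\g(s))\,ds-\int_0^1\Phi\bigl(\Pi(\g(s)+v)\bigr)\,ds\Bigr|\leq e^{-\sqrt n}.
$$
\end{prop}
\begin{proof}
Fix a partition $\mathscr C$ of $M$ into at most $Ce^{\la n/4}$ Borel cells of diameter at most $e^{-\la n/(4d)}$. For a signed measure $\m$, write $\|\m\|:=\sum_{c\in\mathscr C}|\m(c)|$. For a source $(\g,\tau,O)$ with $3L\leq\tau\leq4L$, let
$$
\m_\g(c):=\int_0^1w_\tau(\g(s))\,1_c(f^n\g(s))\,ds .
$$
Call the source {\em admissible} if it is valid and all tangent vectors to $\g$ are very fast. Since $L<\tau$, this does not depend on the variables in $\mathscr Q$. Steps 1--3 concern admissible sources, and Step 4 reduces the proposition to them.

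\step{Step 1. The pieces overlap.} If $w_\tau(\g(s))>0$, then $\tau$ is isolated, so the orbit of $\g(s)$ visits $O$ only at time $\tau$, up to time $2n$. It follows that changing $\omega_Q$ changes the integrand only for $s\in J_Q$. Let $\m_Q(c)$ be the integral over $J_Q$.

Apply Lemma \ref{L_target} with $N=n$, $\e=\la/(10Rd)$, $H=e^{4\la n/5}$, and
$$
T_i=f^{-(n-i)}c,\qquad V=V(c):=\sum_{i<n}\vol(f^{-i}c).
$$
We do this for every cell $c$ and every curve $(\Pi P)_J$, where $P\in\mathscr P_n$ and $J$ is a dyadic interval with $\ell^{1/3}\leq|J|<2\ell^{1/3}$. Let $\mathscr H$ be the event that all the conclusions hold. Its probability is at least $1-e^{Cn-n^2}$.

Validity gives $|\g'|\geq\ell^{2/3}e^{-4RL}$. So if $w_\tau(\g(s))>0$, then $|(f^n\g)'(s)|\geq e^{9\la n/10}$ by the relaxed (G2). The relaxed (G4) gives condition (2) of the lemma. Each $J_Q$ is covered by a bounded number of intervals $J$. Hence on $\mathscr H$,
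$$
\m_Q(c)\leq C\ell^{1/3}\bigl(e^{n^{2/3}}V(c)+e^{-\la n/2}\bigr).
$$
Since $\sum_cV(c)=n\vol(M)$, we obtain on $\mathscr H$
\begin{equation}\label{e_overlap}
\sum_c\max_Q\m_Q(c)\leq\ell^{3/10}.
\end{equation}
The left side is always at most one.

\step{Step 2. Almost surely, for large $n$, every admissible source satisfies}
\begin{equation}\label{e_LLN}
\|\m_\g-\E'\m_\g\|\leq2\ell^{1/8}.
\end{equation}

Outside an event of probability $e^{-n^2/2}$ for the variables not in $\mathscr Q$, the conditional probability of $\mathscr H$ is at least $1-e^{-n}$. Fix such values of these variables. Resampling $\omega_Q$ decreases $\m_\g(c)$ by at most $\m_Q(c)$. So it decreases $\sqrt{\m_\g(c)}$ by at most $\m_Q(c)/\sqrt{\m_\g(c)}$. Also $\sum_Q\m_Q(c)\leq C\m_\g(c)$. The Efron--Stein inequality and (\ref{e_overlap}) give
$$
\sum_c\Var'\sqrt{\m_\g(c)}\leq\E'\sum_c\sum_Q\frac{\m_Q(c)^2}{\m_\g(c)}\leq C\ell^{3/10}.
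$$
Let $\widetilde\m$ be a conditionally independent copy of $\m_\g$. By the Cauchy--Schwarz inequality,
$$
\E'\|\m_\g-\E'\m_\g\|\leq\E'\|\m_\g-\widetilde\m\|\leq2\Bigl(\sum_c\E'\bigl(\sqrt{\m_\g(c)}-\sqrt{\widetilde\m(c)}\bigr)^2\Bigr)^{1/2}\leq\ell^{1/8}.
$$
Now apply (\ref{e_Mc}) to $Z=\|\m_\g-\E'\m_\g\|$. There are $e^{O(n)}$ sources and $n^2$ pairs $(\nu,\delta)$, so (\ref{e_LLN}) follows from the Borel--Cantelli lemma.

\step{Step 3. If $(\g,\tau,O)$ and $(\widetilde\g,\tau,O)$ are valid and $\sup|\g-\widetilde\g|\leq Ce^{-40RL}$, then}
\begin{equation}\label{e_ann}
\|\E'\m_\g-\E'\m_{\widetilde\g}\|\leq e^{-L/3}.
\end{equation}

Fix $s$, and let $x:=f^\tau\g(s)$ and $\widetilde x:=f^\tau\widetilde\g(s)$. Then $|x-\widetilde x|\leq Ce^{-36RL}$. Choose $Q\in\mathscr Q$ whose bump function equals one on a ball containing both points. Define $\widetilde\omega$ from $\omega$ by adding $k^k(F_\omega(x)-F_\omega(\widetilde x))$ to $u_Q$. This vector does not depend on $u_Q$, and its length is at most $e^{-L}$. So $\omega\mapsto\widetilde\omega$ preserves the conditional law, outside sets of measure $Ce^{-L}$. By construction
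$$
F_{\widetilde\omega}(\widetilde x)=F_\omega(x)\qquad\text{and}\qquad DF_{\widetilde\omega}(\widetilde x)=DF_\omega(\widetilde x).
$$

Compare the orbit of $\g(s)$ for $\omega$ with the orbit of $\widetilde\g(s)$ for $\widetilde\omega$. At the times $t\leq\tau$, the points and the derivatives of $f$ at them differ by at most $Ce^{-36RL}$. After time $\tau$ the orbits coincide until they return to $O$. If $w_\tau$ is positive for either of them, there is no return up to time $2n$. In that case the points at time $n$ are equal. Pair the tangent vectors at time zero which have the same direction at time $\tau+1$. Their growth sequences differ by at most $e^{-L}$. So the two profiles are $e^{-L}$--close, and the two values of $w_\tau$ differ by at most $e^{-L/2}$. Integrating over $\omega$ and $s$ gives (\ref{e_ann}).

\step{Step 4. Reduction to sources.} Let $\g$ be an $n$--curve, and $\g^v:=\Pi(\g+v)$. For $t\leq4L$, the curves $f^t\g$ and $f^t\g^v$ are $Ce^{-28RL}$--close in $C^1$. Up to time $4L$, the profiles of $\g(s)$ and $\g^v(s)$ are $e^{-L}$--close.

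Fix $\tau$, and suppose $w_\tau$ is positive at $\g(s)$ or at $\g^v(s)$. Then $\g(s)$ satisfies the relaxed (G1)--(G3) up to time $\tau$, and $\tau$ is isolated from the earlier times. In particular (\ref{e_growth}) holds for $t\leq\tau$, so
$$
\alpha:=|(f^\tau\g)'(s)|\geq e^{\la\tau-(2\la+8\xi)L}\geq1 .
$$
Lemma \ref{L_dist} applies with $T=\tau$, $\e=\la/10$, and $K=2n$. Indeed (b) and (c) are (G3), and (a) holds because $\e\tau\geq9\xi L$. Let $I\ni s$ be the dyadic interval with $\frac12\ell^{1/2}<\alpha|I|\leq\ell^{1/2}$. By the lemma, the curves $f^t\g_I$, $t\leq\tau$, have length at most $(2n)^4\ell^{1/2}$, and
$$
|f^\tau\g_I(u)-f^\tau\g_I(u')|\geq\tfrac14\ell^{1/2}|u-u'|.
$$

Choose $P,\widetilde P\in\mathscr P_n$ within $Ce^{-40Rn}$ in $C^1$ of $\g_I$ and $\g_I+v$. Choose $O$ with center within $\ell$ of $f^\tau\g(s)$. Since $\ell^{1/3}$ is much smaller than $e^{-\sqrt n}$, both $(\Pi P,\tau,O)$ and $(\Pi\widetilde P,\tau,O)$ are valid. They are admissible, because $|\g_I'|\geq e^{-5RL}$ and $|(f^L\g_I)'|\geq e^{(\la-2\xi)L}|\g_I'|$, while the $C^1$ errors are at most $Ce^{-28RL}$.

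By (\ref{e_LLN}) and (\ref{e_ann}), $\|\m_{\Pi P}-\m_{\Pi\widetilde P}\|\leq5\ell^{1/8}$. The function $\Psi$ varies by at most $e^{-\la n/(8d)}$ on a cell, and $w_\tau\cdot(\Psi\circ f^n)$ is $e^{10Rn}$--Lipschitz. So the averages of this function along $\g_I$ and $(\g^v)_I$ differ by at most $6\ell^{1/8}$.

The maximal intervals $I$ obtained in this way are disjoint, and outside them $w_\tau$ vanishes along both curves. Summing over $I$ and $\tau$ gives a total error at most $6n\ell^{1/8}\leq e^{-\sqrt n}$.
\end{proof}

\part{Basins of attraction}

From now on, $\omega$ satisfies the conclusions of Proposition \ref{P_dim}, Lemma \ref{L_top}, and Proposition \ref{P_move}, the last for all of the countably many choices of $\la,\xi,\beta,r$.

\section{Basins are stable under perturbations of a curve}

\begin{thm}\label{T_stable}
Let $\mu$ be an ergodic measure with positive entropy, and let $\s$ be a curve. Suppose that the set of $s$ such that $\s(s)$ is typical for $\mu$ and $\frac1n\log|(f^n\s)'(s)|\to\la_1(\mu)$ has measure larger than $\vartheta\geq0$. Then every curve $\widetilde\s$ in a $C^\infty$ neighborhood of $\s$ satisfies
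$$
|\{s:\widetilde\s(s)\in\Bas(\mu)\}|>\vartheta .
$$
\end{thm}

\subsection{Choice of parameters}\label{S_par}
By Ruelle's inequality for $f$ and $f^{-1}$, $\la_1>0>\la_d$. Let $\la'$ be the largest exponent below $\la_1$. Choose in this order an integer $A\geq80R/\la_1$, a negative power $\beta$ of $A$, rational numbers $\xi,\la>0$, and $r\geq40R/(\la\beta)$, so that
$$
\beta\leq\frac{\la_1}{2000RAd},\qquad\xi\leq\min\Bigl\{\frac{\la_1}{200},\frac{\la_1-\la'}{10}\Bigr\},\qquad0\leq\la_1-\la\leq\frac{\xi\beta}{100}.
$$
These satisfy the requirements of \S\ref{S_move}. Put $n_j:=A^j$ and $L_j:=\beta n_j$. The following lemma is proved in the appendix.

\begin{lem}\label{L_typ}
If $x$ is typical, then for all large $n$ and all $0\leq t_0\leq n$, the profile of $f^{t_0}x$ satisfies {\rm(G1)--(G4)} for some $\tau\in[3L,4L]$.
\end{lem}

The next lemma says that $n$--curves reproduce wherever the weight is positive.

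\begin{lem}\label{L_child}
Let $n$ be large, let $\g$ be an $n$--curve, and suppose $w(\g(s))>0$. There is a dyadic interval $I\ni s$ such that $(f^n\g)_I$ is an $An$--curve, $|I|\leq e^{-\la n}$, and the curves $f^t\g_I$, $t\leq n$, have length at most $1/n$.
\end{lem}
\begin{proof}
Put $L':=AL$ and $T:=n+L'\leq2n$. By (\ref{e_growth}) and the relaxed (G1), Lemma \ref{L_dist} applies with $\e=0$ and $K=e^{10\xi L}$, and $\alpha\geq e^{\la n}$. Take $I\ni s$ with $\frac12e^{-\la L'}<\alpha|I|\leq e^{-\la L'}$. Since $A\geq40$, we have $K^4\leq e^{\xi L'}$ and $\alpha|I|\leq K^{-9}$. The lemma gives
$$
|(f^n\g_I)^{(m)}|\leq e^{-m(2\la-\xi)L'},\qquad|(f^T\g_I)'|\geq\tfrac14e^{-\la L'},\qquad|(f^t\g_I)'|\leq e^{-(\la-\xi)L'}
$$
for $m\leq r$ and $t\leq T$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{T_stable}}
By Egorov's theorem, there is a compact set $G$ of parameters as in the statement, with $|G|>\vartheta$, on which the following are uniform: the convergence of the empirical measures, the convergence of $\frac1n\log|(f^n\s)'|$, the Oseledets estimates, and Lemma \ref{L_typ}. We also assume that $|\s'|$ is bounded below on $G$.

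We can then choose $\nu_j\to\mu$ and $\delta_j\to0$, allowed in \S\ref{S_move} for $n=n_j$, so that (G5) holds for $f^{t_0}\s(s)$ whenever $s\in G$, $t_0\leq n_j$, and $j$ is large. Let $w_j$ be the corresponding weight. Fix a large $j_0$, and put $t_j:=\sum_{j_0\leq i<j}n_i\leq n_j$. Then
\begin{equation}\label{e_one}
w_j(f^{t_j}\s(s))=1\qquad(s\in G,\ j\geq j_0).
\end{equation}

\step{Step 1. The first generation.} Write $L=L_{j_0}$. Consider the dyadic intervals with $\frac12e^{-2\la L}<|I|\leq e^{-2\la L}$ which meet $G$, and let $E_{j_0}$ be their union. Since $G$ is compact, $|E_{j_0}\setminus G|\to0$ as $j_0\to\infty$.

For $s\in G$ and $t'\leq t\leq L$, both $\log|(f^t\s)'(s)|-\la t$ and $\log\|Df^{t-t'}(f^{t'}\s(s))\|-\la(t-t')$ are at most $\xi L/50$ in absolute value. So Lemma \ref{L_dist} applies with $T=L$, $\e=0$, and $K=e^{\xi L/10}$. It shows that each $\s_I$ is an $n_{j_0}$--curve, with strict inequalities. Hence $\widetilde\s_I$ is an $n_{j_0}$--curve for all these $I$, if $\widetilde\s$ is close enough to $\s$.

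\step{Step 2. Later generations.} We define decreasing sets $E_j$ for $\s$, and $\widetilde E_j$ for $\widetilde\s$, starting from $\widetilde E_{j_0}:=E_{j_0}$. Each is a disjoint union of dyadic intervals $I$ such that $(f^{t_j}\s)_I$, respectively $(f^{t_j}\widetilde\s)_I$, is an $n_j$--curve.

To get $E_{j+1}$, apply Lemma \ref{L_child} at every point of $G$, and keep the maximal intervals. This is possible by (\ref{e_one}), and $G\subset E_j$ for all $j$. To get $\widetilde E_{j+1}$, apply the lemma at every $s\in\widetilde E_j$ with $w_j(f^{t_j}\widetilde\s(s))>0$, and keep the maximal intervals.

Suppose $s\in\bigcap_j\widetilde E_j$. Between times $t_j$ and $t_{j+1}$, the orbit of $\widetilde\s(s)$ stays within $1/n_j$ of an orbit which satisfies the relaxed (G5). Since $\nu_j\to\mu$, $\delta_j\to0$, and $n_j\leq At_j$ for $j>j_0$, it follows that
\begin{equation}\label{e_inbasin}
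\widetilde\s(s)\in\Bas(\mu)\qquad\text{for all }s\in\textstyle\bigcap_j\widetilde E_j .
\end{equation}

\step{Step 3. A function which both curves see.} Fix $J>j_0$ and a smooth probability density $\phi$ on $\R^D$ supported in the unit ball. Put $\rho_j:=e^{-40RL_j}$ and $U_J:=1$. For $j=J-1,\dots,j_0$ define
$$
\Phi_j:=w_j\cdot(U_{j+1}\circ f^{n_j}),\qquad U_j(x):=\int\Phi_j\bigl(\Pi(x+\rho_jv)\bigr)\phi(v)\,dv .
$$
Then $0\leq U_j\leq1$, and $U_j$ is $C/\rho_j$--Lipschitz with $C$ independent of $J$. By the choice of $\beta$, $C/\rho_{j+1}\leq e^{\la n_j/(8d)}$. So Proposition \ref{P_move} applies with $\Psi=U_{j+1}$. Put
$$
\mathscr I_j:=\int_{E_j}U_j(f^{t_j}\s(s))\,ds,\qquad\widetilde{\mathscr I}_j:=\int_{\widetilde E_j}U_j(f^{t_j}\widetilde\s(s))\,ds .
$$
Averaging the proposition over $v$ and summing over the intervals of $E_j$, we get
\begin{equation}\label{e_rec}
\Bigl|\mathscr I_j-\int_{E_j}w_j(f^{t_j}\s(s))\,U_{j+1}(f^{t_{j+1}}\s(s))\,ds\Bigr|\leq e^{-\sqrt{n_j}}.
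\end{equation}
The same holds for $\widetilde\s$, $\widetilde E_j$ and $\widetilde{\mathscr I}_j$.

\step{Step 4. An upper bound for $\widetilde\s$.} The integrand in (\ref{e_rec}) vanishes on $\widetilde E_j\setminus\widetilde E_{j+1}$. So $\widetilde{\mathscr I}_j\leq\widetilde{\mathscr I}_{j+1}+e^{-\sqrt{n_j}}$. With $\varrho:=\sum_{j\geq j_0}e^{-\sqrt{n_j}}$, this gives
$$
\widetilde{\mathscr I}_{j_0}\leq|\widetilde E_J|+\varrho .
$$

\step{Step 5. A lower bound for $\s$.} Each interval of $E_{j+2}$ contains a point of $G$. Its length relative to the interval of $E_j$ which contains it is at most $e^{-\la An_j}\leq e^{-40Rn_j}$. So its image under $f^{t_j}\s$ has diameter at most $e^{-40Rn_j}$. By (\ref{e_one}) and the Lipschitz bound for $w_j$, we have $w_j(f^{t_j}\s(s))\geq1-e^{-n_j}$ on $E_{j+2}$. Then (\ref{e_rec}) gives
$$
\mathscr I_j\geq\mathscr I_{j+1}-|E_{j+1}\setminus E_{j+2}|-2e^{-\sqrt{n_j}}.
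$$
The sets $E_{j+1}\setminus E_{j+2}$ are disjoint subsets of $E_{j_0}\setminus G$, and $\mathscr I_J=|E_J|\geq|G|$. Hence
$$
\mathscr I_{j_0}\geq|G|-|E_{j_0}\setminus G|-2\varrho .
$$

\step{Step 6. Conclusion.} We have $|\mathscr I_{j_0}-\widetilde{\mathscr I}_{j_0}|\leq C\rho_{j_0}^{-1}\sup|\s-\widetilde\s|$, uniformly in $J$. Combine this with Steps 4 and 5, and let $J\to\infty$:
$$
\Bigl|\bigcap_j\widetilde E_j\Bigr|\geq|G|-|E_{j_0}\setminus G|-3\varrho-C\rho_{j_0}^{-1}\sup|\s-\widetilde\s| .
$$
The right side exceeds $\vartheta$ if we first take $j_0$ large and then take $\widetilde\s$ close to $\s$. The theorem follows from (\ref{e_inbasin}).\hfill$\Box$

\section{Proofs of the main theorems}

\begin{prop}\label{P_hub}
Let $\Theta\neq0$ be a measure on an unstable family, and suppose $\overline\Theta\ll\mu$ for an invariant measure $\mu$. Then there are a physical SRB measure $\nu$, a number $\vartheta>0$, and a $C^\infty$ open set of curves $\mathscr O$ which meets $\supp\Theta$, such that $|\widetilde\s^{-1}\Bas(\nu)|>\vartheta$ for all $\widetilde\s\in\mathscr O$. If $\mu$ is ergodic, then $\nu=\mu$.
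\end{prop}
\begin{proof}
Let $\nu,\Theta'$ be given by Lemma \ref{L_erg}; if $\mu$ is ergodic take $\mu,\Theta$. By Proposition \ref{P_dim}, $\nu$ is an SRB measure. For $\Theta'$--a.e.\ $\s$, almost every point $\s(s)$ is typical for $\nu$. Fix such a curve in $\supp\Theta$. The set $\{\s'\neq0\}$ has positive measure, so by Lemma \ref{L_top} the hypothesis of Theorem \ref{T_stable} holds for some $\vartheta>0$. This gives $\mathscr O$.

The curves $\Pi(\s+v)$ belong to $\mathscr O$ for all small $v\in\R^D$. By Fubini's theorem, the set of $(s,v)$ with $\Pi(\s(s)+v)\in\Bas(\nu)$ has positive measure. Since $\Pi$ is a submersion, $\Bas(\nu)$ has positive volume.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T_KY} and \ref{T_Gibbs}]
Let $\mu$ be ergodic, with absolutely continuous conditional measures on an unstable or strong unstable lamination. Its leaves are $C^\infty$ and contain the Oseledets space of $\la_1$. Some leaf contains a set of positive leaf volume made of regular points in $\Bas(\mu)$. In a chart of this leaf, at each such point some coordinate vector has exponent $\la_1$. By Fubini's theorem there are a curve $\g$ and a set $W$ with $|W|>0$ such that $\g(W)\subset\Bas(\mu)$ and $\frac1n\log|(f^n\g)'|\to\la_1$ on $W$.

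For any $0<\chi<\la_1$, Proposition \ref{P_curves} now gives $\Theta$ on the family $\K$ associated with $\chi$, such that
\begin{equation}\label{e_SRBcurves}
\Theta(\K)\geq c_0\qquad\text{and}\qquad\overline\Theta\leq\mu .
\end{equation}
So $\mu$ carries curves, and both theorems follow from Proposition \ref{P_dim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T_finite}]
By (\ref{e_SRBcurves}) and Proposition \ref{P_hub}, every SRB measure is physical. Basins are disjoint, so there are at most countably many SRB measures.

Suppose $\mu_1,\mu_2,\dots$ are distinct SRB measures with $\la_1>\chi$. Let $\Theta_i$ satisfy (\ref{e_SRBcurves}) for $\mu_i$. These measures live on one compact set $\K$. Along a subsequence, $\Theta_i\to\Theta\neq0$ and $\mu_i\to\mu$, and $\overline\Theta\leq\mu$. Let $\nu,\mathscr O$ be given by Proposition \ref{P_hub}. Then $\Theta_i(\mathscr O)>0$ for large $i$. For $\Theta_i$--a.e.\ curve, almost every point lies in $\Bas(\mu_i)$. So $\Bas(\mu_i)$ meets $\Bas(\nu)$, and $\mu_i=\nu$ for all large $i$. This is a contradiction.
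\end{proof}

\begin{proof}[Proof of Theorem \ref{T_basin}]
Let $\mathscr Z$ be the set of points with a positive upper exponent which lie in the basin of no SRB measure. It is an invariant Borel set. Suppose it has positive volume.

In a chart, the upper exponent of a point is the upper exponent of one of the coordinate vectors. By Fubini's theorem there are $\chi>0$, a curve $\g$, and a set $W\subset\g^{-1}\mathscr Z$ which satisfy the hypothesis of Proposition \ref{P_curves}. Let $\Theta$ be the resulting measure, and let $\nu,\vartheta,\mathscr O$ be given by Proposition \ref{P_hub}.

By part (2) of Proposition \ref{P_curves} and the invariance of $\mathscr Z$, some $\widetilde\s\in\mathscr O$ satisfies $|\widetilde\s^{-1}\mathscr Z|>1-\vartheta$. But $|\widetilde\s^{-1}\Bas(\nu)|>\vartheta$, and $\Bas(\nu)$ is disjoint from $\mathscr Z$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C_PH}]
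There is $\chi>0$ such that every point has upper exponent larger than $\chi$. By Theorems \ref{T_basin} and \ref{T_finite}, there are finitely many SRB measures, they are physical, and their basins cover almost every point. So there is no other physical measure.
\end{proof}

\part{Appendix: Proofs of standard estimates}

\noindent{\bf Proof of Lemma \ref{L_rec}.}
Partition $M$ by a fine cubical grid of $\R^D$, so that the partition $\mathscr A$ has entropy $h_\mu(f,\mathscr A)>0$. For almost every translate of the grid, the distance to its walls has a $\mu$--integrable power $-\frac12$. By the Borel--Cantelli lemma, for a.e.\ $x$ the point $f^tx$ is at distance at least $c(x)e^{-t}$ from the walls for all $t\geq0$. So for large $k$, the ball $B(x,e^{-3Rk})$ lies in the atom of $\bigvee_{t<k}f^{-t}\mathscr A$ which contains $x$. By the Ornstein--Weiss theorem \cite{OW}, the first return time $p\geq k$ of $x$ to this atom is $\exp(kh_\mu(f,\mathscr A)+o(k))$.

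Take $k:=\lfloor\sqrt n/(6R)\rfloor$, and suppose $|f^px-x|<e^{-\sqrt n}$ with $0<p\leq2n$. If $p<k$, replace $p$ by a multiple in $[k,2k]$. This multiplies the bound on the distance by at most $ke^{2Rk}$. In either case we get a return to $B(x,e^{-3Rk})$ at a time in $[k,2n]$, which is impossible for large $n$. The same argument applies to $f^{-1}$.\hfill$\Box$

\medskip
\noindent{\bf Proof of Lemma \ref{L_dist}.}
Put $h_t(u):=f^t\g(s+u/\alpha)$ for $|u|\leq K^{-9}$, $\kappa:=\la-\e$, and $i:=T-t$. We show by induction on $t$ that
$$
|h_t^{(m)}|\leq K^{4m-2}e^{-(m\kappa-(m-1)\e)i}\qquad(1\leq m\leq r).
$$
Assume this for all $t'<t$, and write $i':=T-t'$. Then $|h_{t'}-x_{t'}|\leq K^{-7}e^{-\kappa i'}$.

For $m\geq2$ write $h_{t'+1}^{(m)}=Df(x_{t'})h_{t'}^{(m)}+\Delta_{t'}$. The error $\Delta_{t'}$ consists of the term $(Df(h_{t'})-Df(x_{t'}))h_{t'}^{(m)}$ and of products of at least two lower derivatives of total order $m$. So
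$$
|\Delta_{t'}|\leq CK^{4m-4}e^{-(m\kappa-(m-2)\e)i'}.
$$
By (a), $h_0^{(m)}$ satisfies the same bound with $i'=T$. Using (c),
$$
|h_t^{(m)}|\leq CK^{4m-3}\sum_{i'\geq i}e^{\la(i'-i)}e^{-(m\kappa-(m-1)\e)i'}\leq C'K^{4m-3}e^{-(m\kappa-(m-1)\e)i},
$$
because $m\kappa-(m-1)\e-\la\geq\la-3\e\geq\la/2$. This proves the bound for $m\geq2$ if $K\geq C'$.

The case $m=2$ gives $|h_t'(u)-h_t'(0)|\leq K^{-3}e^{-\kappa i}$. With (b), this proves the bound for $m=1$ and completes the induction. For $t=T$ it gives the first assertion of the lemma. The second follows from $m\kappa-(m-1)\e\geq m(\la-2\e)$.\hfill$\Box$

\medskip
\noindent{\bf Proof of Lemma \ref{L_typ}.}
Write $x_t:=f^{t_0+t}x$. For $t\leq2n$ and large $n$, the errors in the Oseledets estimates, together with the error $(\la_1-\la)t$, are at most $\xi L/10$. This gives (G1).

Let $v$ be a fast unit vector at $x_0$. Write $v=v_1+v_2$, with $v_1$ in the Oseledets space $E_1$ of $\la_1$ and $v_2$ in the sum of the others. Then $|Df^tv_2|\leq e^{\la't+\xi L/2}$. Since $\la-\la'\geq9\xi$, we get $|Df^Lv_1|\geq\frac12e^{(\la-3\xi)L}$. Hence for $L\leq t\leq2n$,
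$$
|Df^tv_1|\geq e^{\la t-7\xi L/2}\geq2|Df^tv_2| .
$$
This proves (G2) for $t\geq L$, and shows that $|Df^tv|$ is within a factor two of $|Df^tv_1|$ for these $t$. For $t<L$, (G2) follows from (G1) and the definition of ``fast''.

Choose $n_0$ with $\mu(\Omega(n_0))>1-\la/(40Rd)$. By Oseledets' theorem there are $K_1$ and a set $Y\subset\Omega(n_0)$ of positive measure such that for $y\in Y$, $0\leq i\leq i'$, and $u\in E_1(y)$,
$$
\|Df^{i'-i}(f^{-i'}y)\|\leq K_1e^{\la(i'-i)+\la i'/10},\qquad|Df^{-i}u|\leq K_1e^{-9\la i/10}|u| .
$$
By the ergodic theorem, for large $n$ there is $\tau\in[3L,4L]$ with $x_\tau\in Y$, and at most $\la n/(10Rd)$ of the points $x_t$, $t<n$, lie outside $\Omega(n_0)$. This gives (G4) and the first half of (G3). It also gives the second half for $t\geq L$, once $n\geq4K_1$. For $t<L$, (G1) and (G2) give $\zeta_t-\zeta_\tau\leq-\la(\tau-t)+5\xi L$. This suffices, because $\tau-t\geq2L$.\hfill$\Box$

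\begin{thebibliography}{BCS3}
\bibitem[ABV]{ABV} J. F. Alves, C. Bonatti, M. Viana, {\em SRB measures for partially hyperbolic systems whose central direction is mostly expanding}, Invent. Math. 140 (2000).
\bibitem[BO]{BO} S. Ben Ovadia, {\em Symbolic dynamics for non-uniformly hyperbolic diffeomorphisms of compact smooth manifolds}, J. Mod. Dyn. 13 (2018).
\bibitem[BB]{BB} S. Ben Ovadia, D. Burguet, {\em Generalized u-Gibbs measures for $C^\infty$ diffeomorphisms}, preprint (2025).
\bibitem[Be]{Be} P. Berger, {\em Generic family with robustly infinitely many sinks}, Invent. Math. 205 (2016).
\bibitem[BV]{BV} C. Bonatti, M. Viana, {\em SRB measures for partially hyperbolic systems whose central direction is mostly contracting}, Israel J. Math. 115 (2000).
\bibitem[BLM]{BLM} S. Boucheron, G. Lugosi, P. Massart, {\em Concentration inequalities}, Oxford Univ. Press, 2013.
\bibitem[BEFR]{BEFR} A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, {\em Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, preprint (2025).
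\bibitem[Bu]{Bu} D. Burguet, {\em SRB measures for $C^\infty$ surface diffeomorphisms}, Invent. Math. 235 (2024).
\bibitem[BLT]{BLT} D. Burguet, G. Liao, Y. Tong, {\em Entropic continuity of Lyapunov exponents in arbitrary dimension}, arXiv:2611.34165.
\bibitem[BCS1]{BCS1} J. Buzzi, S. Crovisier, O. Sarig, {\em Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. 195 (2022).
\bibitem[BCS2]{BCS2} J. Buzzi, S. Crovisier, O. Sarig, {\em On the existence of SRB measures for $C^\infty$ surface diffeomorphisms}, Int. Math. Res. Not. (2023).
\bibitem[BCS3]{BCS3} J. Buzzi, S. Crovisier, O. Sarig, {\em Strong positive recurrence and exponential mixing for diffeomorphisms}, arXiv:2501.07455.
\bibitem[FKYY]{FKYY} P. Frederickson, J. Kaplan, E. Yorke, J. Yorke, {\em The Liapunov dimension of strange attractors}, J. Differential Equations 49 (1983).
\bibitem[Gr]{Gr} M. Gromov, {\em Entropy, homology and semialgebraic geometry}, Ast\'erisque 145--146 (1987).
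\bibitem[HSY]{HSY} B. Hunt, T. Sauer, J. Yorke, {\em Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).
\bibitem[KH]{KH} V. Kaloshin, B. Hunt, {\em Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. 165 (2007).
\bibitem[KY]{KY} J. Kaplan, J. Yorke, {\em Chaotic behavior of multidimensional difference equations}, Lecture Notes in Math. 730, Springer, 1979.
\bibitem[Ka]{Ka} A. Katok, {\em Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).
\bibitem[Le]{Le} F. Ledrappier, {\em Some relations between dimension and Lyapounov exponents}, Comm. Math. Phys. 81 (1981).
\bibitem[LY1]{LY1} F. Ledrappier, L.-S. Young, {\em The metric entropy of diffeomorphisms I, II}, Ann. of Math. 122 (1985).
\bibitem[LY2]{LY2} F. Ledrappier, L.-S. Young, {\em Dimension formula for random transformations}, Comm. Math. Phys. 117 (1988).
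\bibitem[OW]{OW} D. Ornstein, B. Weiss, {\em Entropy and data compression schemes}, IEEE Trans. Inform. Theory 39 (1993).
\bibitem[Pa]{Pa} J. Palis, {\em A global view of dynamics and a conjecture on the denseness of finitude of attractors}, Ast\'erisque 261 (2000).
\bibitem[PS]{PS} Ya. Pesin, Ya. Sinai, {\em Gibbs measures for partially hyperbolic attractors}, Ergodic Theory Dynam. Systems 2 (1982).
\bibitem[Sa]{Sa} O. Sarig, {\em Symbolic dynamics for surface diffeomorphisms with positive entropy}, J. Amer. Math. Soc. 26 (2013).
\bibitem[Ts]{Ts} M. Tsujii, {\em Physical measures for partially hyperbolic surface endomorphisms}, Acta Math. 194 (2005).
\bibitem[Vi]{Vi} M. Viana, {\em Dynamics: a probabilistic and geometric perspective}, Proc. ICM Berlin, Vol. I, 1998.
\bibitem[Yo]{Yo} Y. Yomdin, {\em Volume growth and entropy}, Israel J. Math. 57 (1987).
\bibitem[Y]{Y} L.-S. Young, {\em Dimension, entropy and Lyapunov exponents}, Ergodic Theory Dynam. Systems 2 (1982).
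\end{thebibliography}
\end{document}
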